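\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
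\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SO}{SO}

\begin{document}

\title{Outer Actions of Compact Lie Groups on Factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An outer action of a finite group on a factor is automatically minimal. For the circle group this is false. We show that, among compact Lie groups, central tori are the only obstruction: an outer action on a factor with separable predual is minimal if and only if its restriction to the connected center of the identity component is minimal. All outer actions of a compact Lie group are minimal exactly when its Lie algebra is semisimple. The proof studies a hypergroup of unital completely positive maps on the relative commutant of the factor in the crossed product.

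As a consequence, a compact Lie group with semisimple Lie algebra has only one outer action on the hyperfinite $\mathrm{II}_1$ factor, up to conjugacy. When the group is connected, we classify all of its actions on this factor by a normal subgroup and a probability measure on the dual of that subgroup.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

There are two ways of saying that a compact group $G$ acts freely on a factor $\M$. The first looks at one group element at a time: the action is \emph{outer} if no element other than the identity acts by an inner automorphism. The second looks at the whole group: the action is \emph{minimal} if it is faithful and the fixed point algebra $\M^G$ has trivial relative commutant. Minimality is equivalent to \emph{strict outerness}, namely to $\M'\cap(\M\rtimes G)=\CC1$ \cite{Va01}. It is the condition that the theory needs. It is the hypothesis of the Galois correspondence of Izumi, Longo and Popa \cite{ILP98}, and of the uniqueness theorem on the hyperfinite $\mathrm{II}_1$ factor $\R$, announced by Ocneanu and by Popa and Wassermann, and proved by Masuda and Tomatsu \cite{MT07}.

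For finite groups the two conditions agree, as one sees by comparing Fourier coefficients, and all actions on $\R$ were classified by Jones \cite{Jo80}. For continuous groups an element of the crossed product has no pointwise Fourier coefficients, and the two conditions differ, cf.\ \cite{Va05}. For instance, the dual circle action on the crossed product by a Bernoulli shift is outer, while its fixed point algebra is abelian. Actions of compact abelian groups on $\R$ were classified in \cite{JT84}. The classification of arbitrary actions of non-abelian compact groups is described as far from complete in the introduction of \cite{MT07}.

It is thus natural to ask when outerness implies minimality. Bannon, Marrakchi and Ozawa \cite{BMO20} showed that it does if $\M$ is full, and Marrakchi and Vaes \cite{MV21} obtained strict outerness for locally compact groups under the same assumption. Morando \cite{Mo24} treated semifinite factors, assuming that no non-trivial group element is approximately inner. These results do not apply to $\R$, all of whose automorphisms are approximately inner. See also \cite{HM26} for recent progress on flows, and \cite{Ni26} for compact group actions with the Rohlin property. The closest earlier result for a non-abelian connected group is Wassermann's classification of the ergodic actions of $\SU(2)$ \cite{Wa88b}, which concerns the extreme case $\M^G=\CC1$.

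In this work we settle the question for compact Lie groups, with no assumption on the factor other than separability of the predual. The hypergroup language comes from the work of Bischoff, Del Vecchio and Giorgetti on conformal nets \cite{BDG23}, see also \cite{BDG21}. When an inclusion has too few automorphisms, they describe it by a hypergroup of unital completely positive maps, called \emph{quantum operations}, which is controlled by a locality relation. The inclusion $\M\subset\M\rtimes G$ is of this kind: if $G$ is connected and semisimple there is no dual group of automorphisms, but every representation of $G$ gives a unital completely positive map. We let these maps act on $\M'\cap(\M\rtimes G)$, where a locality relation holds automatically (Lemma \ref{identities}).

Our first main result (Theorem \ref{minimal}) says that an outer action of a compact Lie group is minimal as soon as its restriction to the connected center of the identity component is minimal. Moreover, every outer action of $G$ is minimal if and only if the Lie algebra of $G$ is semisimple. To our knowledge this is new already for $G=\SU(2)$ and $\M=\R$. It follows from a description of the relative commutant for an arbitrary action of a compact connected Lie group (Theorem \ref{relcomm}): it is generated by the contribution of the inner automorphisms and by that of the center of $G$.

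Our second main result (Theorem \ref{classification}) classifies up to conjugacy all actions on $\R$ of a compact connected semisimple Lie group. The invariants are the subgroup of elements that act by inner automorphisms, and the traces of the isotypic projections of a representation implementing it. They are the analogues of two of the invariants of \cite{Jo80}.

In the proof, the quantum operations become random walks on the spectrum of the center of $\M\rtimes G$ (Section \ref{secorbits}). Their graphs generalize the multiplicity graphs of ergodic actions \cite{Wa89}, \cite{Wa88b}, \cite{DY13}, and we rely on the finiteness theorem of H{\o}egh-Krohn, Landstad and St{\o}rmer \cite{HLS81}. An infinite orbit produces a generator of a one-parameter group of inner automorphisms (Section \ref{secinfinite}). On a finite orbit, a non-central conjugacy class in the spectrum produces classes closer and closer to the identity, which contradicts polynomial growth (Section \ref{secfinite}). This last step is modeled on the commutator argument of Frobenius, Bieberbach and Zassenhaus, and on its use for groups of polynomial growth in \cite{ST10}.

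\section{Actions and relative commutants}\label{secprelim}

Throughout, $G$ is a compact Lie group with identity $e$, identity component $G^0$ and center $Z(G)$. We fix a factor $\M$ with separable predual and a pointwise ultraweakly continuous action $\alpha$ of $G$ on $\M$. The letters $\pi,\sigma$ stand for finite-dimensional continuous unitary representations, and $\pi$ acts on a space $V_\pi$ of dimension $d_\pi$.

\begin{defi}
The \textbf{inner part} of $\alpha$ is the normal subgroup $\Lambda(\alpha):=\{g\in G:\alpha_g\text{ is inner}\}$. The action is \textbf{outer} if $\Lambda(\alpha)=\{e\}$. It is \textbf{minimal} if it is faithful and $(\M^G)'\cap\M=\CC1$.
\end{defi}

The crossed product $\M\rtimes G$ is generated by $\M$ and by unitaries $\lambda_g$ implementing $\alpha$. Let
\[
\Z:=\M'\cap(\M\rtimes G),\qquad \beta_g:=\Ad\lambda_g .
\]
By \cite[Proposition 6.2]{Va01}, $\alpha$ is minimal if and only if $\Z=\CC1$. The action $\beta$ preserves $\Z$, and $\Z^G$ is the center of $\M\rtimes G$.

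Let $\cP(G)$ be the *-algebra of matrix coefficients of representations of $G$. For $f\in\cP(G)$ write
\[
f(gh)=\sum f_{(1)}(g)f_{(2)}(h),\qquad \check f(g):=f(g^{-1}),\qquad f^\sharp:=\overline{\check f},\qquad f^g(h):=f(g^{-1}hg).
\]
We use Tannaka duality in the following form \cite[Chapter VI]{Ch46}. A character of the algebra $\cP(G)$ is the evaluation at a point of $G$ if and only if it preserves the involution, if and only if it sends each matrix $[\pi_{ij}]$ to a unitary. The point derivations of $\cP(G)$ at $e$ are the derivatives $f\mapsto\xi(f)$ along the elements $\xi$ of the complexified Lie algebra.

The dual coaction gives normal unital *-homomorphisms
\[
\delta_\pi:\M\rtimes G\to\End(V_\pi)\otimes(\M\rtimes G),\qquad \delta_\pi(a\lambda_g)=\pi(g)\otimes a\lambda_g .
\]
Their entries make $\M\rtimes G$ a $\cP(G)$-module, with $f\cdot(a\lambda_g)=f(g)a\lambda_g$ and $\delta_\pi(z)=[\pi_{ij}\cdot z]$. The maps $z\mapsto f\cdot z$ are normal and $\M$-bimodular, so they preserve $\Z$. For a closed subgroup $H$, we identify $\M\rtimes H$ with the subalgebra generated by $\M$ and $\lambda(H)$. If $H$ is normal, then
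\begin{equation}\label{fixedpoints}
\M\rtimes H=\{z\in\M\rtimes G:\delta_\pi(z)=1\otimes z\text{ for every $\pi$ trivial on }H\},
\end{equation}
see \cite[Chapter VII]{NT79}, \cite[Section 3]{BB18}.

\begin{lem}\label{identities}
For $f\in\cP(G)$ and $z,z'\in\M\rtimes G$ one has
\begin{gather}
f\cdot(zz')=\sum(f_{(1)}\cdot z)(f_{(2)}\cdot z'),\qquad (f\cdot z)^*=f^\sharp\cdot z^*,\qquad \beta_g(f\cdot z)=f^g\cdot\beta_g(z),\label{product}\\
z\,(f\cdot z')=\sum f_{(2)}\cdot\big((\check f_{(1)}\cdot z)\,z'\big).\label{parts}
\end{gather}
If $z\in\Z$ and $\beta_g(z)=\sum_kf_k(g)z_k$ is a finite sum with $f_k\in\cP(G)$, $z_k\in\Z$, then the following \textbf{locality} relation holds:
\begin{equation}\label{locality}
z'z=\sum_kz_k\,(f_k\cdot z').
\end{equation}
\end{lem}

\begin{proof}
By normality, it suffices to check \eqref{product} and \eqref{parts} on elements $a\lambda_g$, where they are immediate. Likewise, \eqref{locality} reduces to $a\lambda_gz=\beta_g(z)a\lambda_g$.
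\end{proof}

In algebraic terms, $\Z$ is a braided commutative Yetter--Drinfeld algebra, a well known structure, cf.\ \cite{NY14}. Relation \eqref{locality} takes the place of the commutation relation between charged fields in \cite{BDG21}.

\begin{lem}\label{eigenvectors}
Let $g\in G$ and $0\neq z\in\Z$ be such that $f\cdot z=f(g)z$ for all $f\in\cP(G)$. Then $z$ is a multiple of $v^*\lambda_g$, where $v\in\M$ is a unitary with $\alpha_g=\Ad v$. If $g=e$, then $z$ is a scalar.
\end{lem}

\begin{proof}
By \eqref{fixedpoints}, $a:=z\lambda_g^*$ lies in $\M$. It satisfies $ba=a\alpha_g(b)$ for $b\in\M$, and $\M$ is a factor.
\end{proof}

\begin{lem}\label{finiteext}
Let $H\subset G$ be an open normal subgroup with $\M'\cap(\M\rtimes H)=\CC1$. Then $\Z$ is spanned by the unitaries $v^*\lambda_g$ with $g\in\Lambda(\alpha)$, $\alpha_g=\Ad v$.
\end{lem}

\begin{proof}
The algebra $\Z$ is the direct sum of the $\cP(G)$-modules $\E=\Z\cap(\M\rtimes H)\lambda_k$, where $k$ runs over coset representatives. Since $\E^*\E$ and $\E\E^*$ consist of scalars, $\E$ is zero or is spanned by a unitary. In the second case $\cP(G)$ acts on $\E$ by a character sending each $[\pi_{ij}]$ to a unitary, and Lemma \ref{eigenvectors} applies.
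\end{proof}

\begin{lem}\label{grading}
Let $G$ be connected. Let $\E\subset\Z$ be a linear subspace, stable under $\beta$ and $\cP(G)$, such that $\E^*\E\subset\M\rtimes Z(G)$. Then $\E\subset\M\rtimes Z(G)$.
\end{lem}

\begin{proof}
Assume $\E\neq0$ and let $p\in\Z$ be the supremum of the range projections of its elements. It is $\beta$-invariant, hence central. From $\delta_\sigma(\E)\subset\End(V_\sigma)\otimes\E$ we get $\delta_\sigma(p)\leq1\otimes p$, so that $(f\cdot p)(1-p)=0$ for all $f$. By \eqref{parts}, also $p(f\cdot(1-p))=0$. Hence $f\cdot p=f(e)p$, and $p=1$ by Lemma \ref{eigenvectors}.

Let $\pi$ be trivial on $Z(G)$. For $z,z'\in\E$ we have $\delta_\pi(z)^*\delta_\pi(z')=1\otimes z^*z'$. There is thus a unique isometry $w$ with $w(1\otimes z)=\delta_\pi(z)$ for all $z\in\E$. It commutes with $1\otimes\Z'$, so its entries $w_{ij}$ lie in $\Z$, and $\pi_{ij}\cdot z=w_{ij}z$. Since $\cP(G)$ is commutative, $f\cdot(w_{ij}z)=w_{ij}(f\cdot z)$. This reads $\delta_\sigma(w_{ij})\delta_\sigma(z)=(1\otimes w_{ij})\delta_\sigma(z)$. As $p=1$, it follows that $\delta_\sigma(w_{ij})=1\otimes w_{ij}$ for all $\sigma$. So $w$ is a scalar unitary matrix.

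Therefore $\cP(G/Z(G))$ acts on $\E$ by the evaluation at a point. This point is central, because $\E$ is $\beta$-stable. The group $G/Z(G)$ has trivial center, and we conclude by \eqref{fixedpoints}.
\end{proof}

\section{Quantum operations and their orbits}\label{secorbits}

In Sections \ref{secorbits}--\ref{secfinite} we assume that $G=S\times T$, where $T$ is a torus and $S$ is non-trivial, connected and semisimple. We work in the fixed point algebra $\Y:=\Z^T$, which is stable under $\beta$ and $\cP(G)$. Representations are now representations of $S$, and $\cP:=\cP(S)\subset\cP(G)$. The characters $\chi$ of $T$ act on $\Y$ by automorphisms $\theta_\chi(z):=\chi\cdot z$, which commute with $\beta$ and with $\cP$.

\begin{defi}
The \textbf{quantum operation} associated with $\pi$ is the normal unital completely positive map $\phi_\pi:=(\tr\otimes\id)\circ\delta_\pi$ on $\Y$, where $\tr$ is the normalized trace.
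\end{defi}

Thus $\phi_\pi$ is the action of the normalized character of $\pi$. These maps commute with $\beta$ and satisfy $\phi_\pi\circ\phi_\sigma=\phi_{\pi\otimes\sigma}$, which is a convex combination of the operations of the irreducible constituents. They form an action of the dual hypergroup of $S$. The name is borrowed from \cite{BDG23}, although extremality plays no role here.

Fix an embedding $S\subset\SO(s)$. Let $\cP_n$ be the space of polynomials of degree at most $n$ in the matrix entries, restricted to $S$. It is the coefficient space of $\pi_0^{\otimes n}$, where $\pi_0$ is the sum of $\CC^s$ and of $s$ copies of the trivial representation. We say that $\pi$ has \textbf{degree} at most $n$ if its coefficients lie in $\cP_n$. Then $\cP=\bigcup_n\cP_n$, and
\[
D_n:=\dim\cP_n=\sum_{\pi\in\Irr(S),\,\deg\pi\leq n}d_\pi^2\leq(n+1)^{s^2}.
\]
If $S$ acts on a space $\E$, let $\E_{\leq n}$ be the sum of the isotypic components of degree at most $n$. The spaces $\Y_{\leq n}$ are self-adjoint, $\Y_{\leq n}\Y_{\leq m}\subset\Y_{\leq n+m}$, and $\cP_m\cdot\Y_{\leq n}\subset\Y_{\leq n+2m}$ by \eqref{product}. If $f=\sum_\pi\Tr(a_\pi\pi(\cdot))\in\cP_n$, the Cauchy--Schwarz inequality and the Plancherel formula give
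\begin{equation}\label{normbound}
\|f\cdot z\|\leq\sum_\pi\|a_\pi\|_1\|z\|\leq D_n^{1/2}\|f\|_\infty\|z\| .
\end{equation}
We measure distances in $S$ by the Hilbert--Schmidt norm $|g-h|$, which is bi-invariant. Let
\[
\ell(g):=|g-e|^2=2s-2\Tr g .
\]
Then $\ell\in\cP_1$, and the normalized character of $\pi_0$ is $\eta:=1-\ell/4s$, with values in $[0,1]$.

Choose an ultraweakly dense unital *-subalgebra $\A^0\subset\bigcup_n\Y_{\leq n}$ of countable dimension, stable under $\beta$ and $\cP(G)$. Let $\A$ be its norm closure and let $E:=\int_S\beta_g\dd g$. The algebra $\A^S=E(\A)$ is central, so $\A^S=C(X)$ for a compact metrizable space $X$. A faithful normal state on $\Y^S$ gives a probability measure $\mu$ with $\Y^S=L^\infty(X,\mu)$.

For $x\in X$, let $I_x$ be the closed ideal of $\A$ generated by the functions vanishing at $x$. Let $\A_x:=\A/I_x$, with quotient map $b\mapsto b_x$. The group $S$ acts ergodically on $\A_x$, and the unique invariant state $\tau_x(b_x)=E(b)(x)$ is faithful. By \cite{HLS81}, the invariant state of an ergodic action of a compact group is a trace, and every irreducible $\pi$ occurs with multiplicity at most $d_\pi$. In particular, $\dim(\A_x)_{\leq n}\leq D_n$.

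\begin{lem}\label{graph}
For every $x\in X$ and every $\pi$ there are a finite set $X_\pi(x)\subset X$ and injective equivariant *-homomorphisms $\delta_\pi^{x,y}:\A_y\to\End(V_\pi)\otimes\A_x$, $y\in X_\pi(x)$, with mutually orthogonal ranges, such that
\begin{equation}\label{fibrewise}
\delta_\pi(b)_x=\sum_{y\in X_\pi(x)}\delta_\pi^{x,y}(b_y),\qquad b\in\A .
\end{equation}
Moreover:
\begin{enumerate}
\item For $a\in C(X)$ one has $\phi_\pi(a)(x)=\sum_{y\in X_\pi(x)}p_\pi(x,y)a(y)$, where $p_\pi(x,y)\geq d_\pi^{-2}$.
\item The relation ``$y\in X_\pi(x)$ for some $\pi$'' is an equivalence relation.
\end{enumerate}
\end{lem}

\begin{proof}
The map $b\mapsto\delta_\pi(b)_x$ intertwines $\beta$ with $\Ad\pi\otimes\beta$. So it sends $C(X)$ into the finite-dimensional algebra $(\End(V_\pi)\otimes\A_x)^S$. Hence $\delta_\pi(a)_x=\sum_{y\in X_\pi(x)}a(y)q_y$ for a finite set $X_\pi(x)$ and non-zero projections $q_y$ with sum $1$. As $C(X)$ is central, $b\mapsto\delta_\pi(b)_xq_y$ is a *-homomorphism vanishing on $I_y$. This defines $\delta_\pi^{x,y}$.

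The element $(\tr\otimes\id)(q_y)$ is invariant, hence a scalar $p_\pi(x,y)$. Averaging over the $d_\pi^2$ Weyl unitaries of $V_\pi$ shows that $q_y\leq d_\pi^2\,p_\pi(x,y)1$, which gives (1). By uniqueness of the invariant state,
\begin{equation}\label{traces}
(\tr\otimes\tau_x)\circ\delta_\pi^{x,y}=p_\pi(x,y)\,\tau_y ,
\end{equation}
so $\delta_\pi^{x,y}$ is injective.

The relation in (2) is reflexive, and it is transitive because $\phi_\pi\circ\phi_\sigma=\phi_{\pi\otimes\sigma}$. For symmetry, suppose $x\notin X_{\bar\pi}(y)$. Choose $a\in C(X)$ vanishing on $X_{\bar\pi}(y)$ with $a(x)=1$. Then $\check\pi_{ik}\cdot a\in I_y$ for all $i,k$. So there are functions $a'$ with $a'(y)=1$ for which all $(\check\pi_{ik}\cdot a)a'$ are arbitrarily small in norm. By \eqref{parts}, $(1\otimes a)\delta_\pi(a')$ is then arbitrarily small, and so is $\delta_\pi(a')_x$. Hence $y\notin X_\pi(x)$.
\end{proof}

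The equivalence classes are countable, and we call them \textbf{orbits}. A \textbf{field} on a union of orbits is a family $z=(z_x)$ with $z_x\in\A_x$. Formula \eqref{fibrewise} defines $\delta_\pi(z)$, hence $f\cdot z$, for any field. For an orbit $\cO$ we consider the *-algebra of possibly unbounded fields
\[
\Gamma(\cO):=\bigcup_n\prod_{x\in\cO}(\A_x)_{\leq n}.
\]
On a finite set, an element of $\Gamma(\cO)_{\leq n}$ agrees with an element of $\A_{\leq n}$, by a partition of unity. Since $(f\cdot z)_x$ involves finitely many coordinates of $z$, the algebra $\Gamma(\cO)$ is a $\cP$-module in which \eqref{product}--\eqref{locality} and the degree bounds above hold. So does \eqref{normbound}, for the supremum norm.

\begin{defi}
Let $\fs$ be the Lie algebra of $S$ and $\xi\in\fs_\CC$. A field $z\in\Gamma(\cO)$ has \textbf{slope} $\xi$ if $f\cdot z=f(e)z+\xi(f)1$ for all $f\in\cP$, that is,
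\[
\delta_\pi(z)=1\otimes z+d\pi(\xi)\otimes1\quad\text{for all }\pi .
\]
It is \textbf{invariant} if it has slope $0$. The orbit is \textbf{factorial} if its only invariant fields are the multiples of $1$.
\end{defi}

The invariant fields form a $\beta$-stable *-subalgebra, which is central by \eqref{locality}. By \eqref{product}, if $z$ has slope $\xi$, then $\beta_g(z)$ has slope $\Ad_g\xi$. A field with a slope can be recovered from a single point:

\begin{lem}\label{onepoint}
Let $x\in\cO$. Let $L_{n,x}$ be the space of pairs $(a,\xi)\in(\A_x)_{\leq n}\oplus\fs_\CC$ such that
\[
1\otimes a+d\pi(\xi)\otimes1\in\delta_\pi(\A^0_{\leq n})_x\quad\text{for all }\pi .
\]
Then $(a,\xi)\in L_{n,x}$ if and only if $a=z_x$ for a field $z\in\Gamma(\cO)_{\leq n}$ with slope $\xi$. This field is unique.
\end{lem}

\begin{proof}
The space $\delta_\pi(\A_{\leq n})_x$ is finite-dimensional, so it equals $\delta_\pi(\A^0_{\leq n})_x$. This gives the ``if'' part. By injectivity of the maps $\delta_\pi^{x,y}$, a field $r$ on $\cO$ with $(f\cdot r)_x=0$ for all $f$ is zero. This gives uniqueness.

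Let $(a,\xi)\in L_{n,x}$. For each $k$ choose $b_k\in\A^0_{\leq n}$ such that $(f\cdot b_k)_x=f(e)a+\xi(f)1$ for $f\in\cP_k$. By injectivity again, $(b_k)_y$ is eventually constant for each $y\in\cO$. The limit field $z$ satisfies the same equation for all $f\in\cP$. Put $r:=f\cdot z-f(e)z-\xi(f)1$. The Leibniz rule gives $(f'\cdot r)_x=0$ for all $f'$, so $r=0$.
\end{proof}

A field defined for almost every $x$ is \textbf{measurable} if $x\mapsto\tau_x(b_xz_x)$ is measurable for all $b\in\A$. We refer to \cite[Part II]{Di81} for direct integrals. The spaces $(\A_x)_{\leq n}$ and $\delta_\pi(\A^0_{\leq n})_x$ are spanned by countably many measurable vector fields, so the orthogonal projections onto them are measurable. Hence $L_{n,x}$ is a countable intersection of kernels of measurable fields of linear maps, and \emph{the spaces $L_{n,x}$ form a measurable field}.

Each $\theta_\chi$ induces a homeomorphism of $X$ and isomorphisms between the corresponding fibers. These carry orbits to orbits and respect $\beta$ and the $\cP$-module structure. So $\theta$ acts on fields, and it fixes any field that is determined on each orbit by this structure, without choices.

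\begin{lem}\label{global}
Every null set is contained in a null union of orbits. Bounded measurable fields, modulo null sets, form a *-subalgebra of $\Y$ containing $\A$. On it, the operations $\delta_\pi$ and $\theta_\chi$ defined for fields agree with those of $\Y$.

In particular, a bounded measurable field that is fixed by $\theta$ and invariant on almost every orbit is almost everywhere equal to a constant scalar.
\end{lem}

\begin{proof}
The state $\mu\circ\phi_\pi$ on $L^\infty(X,\mu)$ is normal. So $\int p_\pi(x,N)\dd\mu(x)=0$ for every Borel null set $N$, which gives the first claim.

The GNS space of the faithful normal trace $\mu\circ E$ on $\Y$ is $\int^\oplus L^2(\A_x,\tau_x)\dd\mu$. Since $\Y$ is generated by $\A$ and contains the diagonal algebra, $\Y=\int^\oplus\A_x''\dd\mu$. Hence a bounded measurable field $z$ is an element of $\Y$. Choose a bounded sequence $b_k\in\A$ converging strongly to $z$. After passing to a subsequence, $\|(b_k)_y-z_y\|_2\to0$ outside a null union of orbits. By \eqref{traces}, $\delta_\pi(b_k)_x$ converges almost everywhere to the field given by \eqref{fibrewise} for $z$. By normality, $\delta_\pi(b_k)$ converges in $L^2$ to $\delta_\pi(z)$ computed in $\Y$. So the two agree. The same argument applies to $\theta_\chi$. The last statement follows from Lemma \ref{eigenvectors}, because $\cP$ and the characters of $T$ generate $\cP(G)$.
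\end{proof}

\begin{prop}\label{dichotomy}
Either almost every orbit is factorial, or $\Y\subset\M\rtimes(H\times T)$ for a proper closed normal subgroup $H$ of $S$.
\end{prop}

\begin{proof}
Let $\pi$ be irreducible and non-trivial. On an orbit $\cO$, consider the columns $c=(c_i)\in V_\pi\otimes\Gamma(\cO)$ that are fixed by $\pi\otimes\beta$ and whose entries are invariant fields. For two such columns, $c^*c'$ is invariant and fixed by $\beta$. By the uniqueness in Lemma \ref{onepoint}, it is a multiple of $1$. So the columns form a Hilbert space, which embeds isometrically in the finite-dimensional space $(V_\pi\otimes\A_x)^S$ for each $x\in\cO$. Let $(c^k)$ be an orthonormal basis and put $Q:=\sum_kc^kc^{k*}$.

The projection $Q$ does not depend on the basis. As $\cO$ varies, its entries form bounded invariant fields fixed by $\theta$. They are measurable, because $\{a:(a,0)\in L_{n,x}\}$ is a measurable field of subspaces. By Lemma \ref{global}, $Q$ is almost everywhere a constant scalar matrix. It commutes with $\pi$, so it is $0$ or $1$. If it is $0$ for all such $\pi$, then almost every orbit is factorial.

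Suppose $Q=1$ for some $\pi$. We have $\beta_g(c_i^k)=\sum_j\check\pi_{ij}(g)c_j^k$, so \eqref{locality} gives $zc_i^k=\sum_jc_j^k(\check\pi_{ij}\cdot z)$ for $z\in\Gamma(\cO)$. Multiply by the central element $c_l^{k*}$ and sum over $k$. The result is $\check\pi_{il}\cdot z=\check\pi_{il}(e)z$. This holds on almost every orbit, hence on $\A^0$, hence on $\Y$. Since $\det\pi=1$, the functions $\check\pi_{il}$ generate $\cP(S/H)$ as an algebra, where $H:=\ker\pi$. We conclude by \eqref{fixedpoints}.
\end{proof}

\section{Infinite orbits}\label{secinfinite}

The next proposition rests on an alternative. Either the $\cP$-module $\Gamma(\cO)$ has a Jordan block at $e$, or the random walk converges faster than any power of the time. In the second case the orbit must be finite.

\begin{prop}\label{slope}
Let $\cO$ be an infinite factorial orbit. Then some field in $\Gamma(\cO)$ has non-zero slope.
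\end{prop}

\begin{proof}
Let $\fm:=\{f\in\cP:f(e)=0\}$. Let $W$ be the space of linear functionals on $\Gamma(\cO)$ that depend on finitely many coordinates and vanish on all but finitely many isotypic components. Such functionals are bounded for the supremum norm, and they separate points. For $\omega\in W$ and $f\in\cP$, the functional $(\omega f)(z):=\omega(f\cdot z)$ depends on finitely many coordinates. By \eqref{product}, its translates under $S$ span a finite-dimensional space. So $\omega f\in W$, and $W$ is a $\cP$-module.

Suppose first that $W\fm\neq W\fm^2$. Both spaces are $S$-stable, so they differ within some isotypic component of $W$. This component is a direct sum over $\cO$ of finite-dimensional spaces, and its algebraic dual is the corresponding component of $\Gamma(\cO)$. Hence there is $z\in\Gamma(\cO)$ annihilated by $W\fm^2$ but not by $W\fm$. That is, $\fm^2\cdot z=0$ and $\fm\cdot z\neq0$. The fields in $\fm\cdot z$ are invariant, hence scalar. So $f\cdot z=f(e)z+\xi(f)1$, where $\xi$ is a non-zero functional vanishing on $\CC1+\fm^2$. Such a functional is a point derivation at $e$, and we are done.

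Suppose now that $W\fm=W\fm^2$, so that $W\fm=W\fm^{2k}$ for every $k\geq1$. We show that $\cO$ is finite. Fix $x\in\cO$ and regard $\tau_x$ as an element of $W$. Given $f\in\fm$ and $k$, write $\tau_xf=\sum_i\omega_if_i$ as a finite sum with $f_i\in\fm^{2k}$. Each $|f_i|$ is bounded by a multiple of $\ell^k$, and $\eta^n\leq\exp(-n\ell/4s)$. Thus $\|f_i\eta^n\|_\infty=O(n^{-k})$. Since $k$ is arbitrary and $D_n$ grows polynomially, \eqref{normbound} gives
\begin{equation}\label{decay}
\sup\big\{|\tau_x(f\eta^n\cdot a)|:a\in\ell^\infty(\cO),\ \|a\|\leq1\big\}=O(n^{-k})\quad\text{for every }k .
\end{equation}

Let $\nu_n:=p_{\pi_0^{\otimes n}}(x,\cdot)$, so that $\nu_n(a)=\tau_x(\eta^n\cdot a)$. Its support $\cO_n$ is the union of the sets $X_\pi(x)$ with $\pi$ irreducible of degree at most $n$. These finite sets increase to $\cO$. By \eqref{decay} with $f=1-\eta$, the measures $\nu_n$ converge to a probability measure $\nu$ on $\cO$, and $\|\nu-\nu_n\|_1=O(n^{-k})$ for every $k$. By \eqref{decay} with $f=1-\tr\pi$, the measure $\nu$ is stationary for every $p_\pi$. In particular it has full support, by Lemma \ref{graph}.

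If $y\in\cO_{n+1}\setminus\cO_n$, then $y\in X_\pi(x)$ for some $\pi$ with $d_\pi^2\leq D_{n+1}$. Therefore
\[
\nu(x)D_{n+1}^{-1}\leq\nu(x)p_\pi(x,y)\leq\nu(y)\leq\|\nu-\nu_n\|_1 .
\]
This fails for large $n$. So $\cO$ is finite, contrary to the assumption.
\end{proof}

\begin{cor}\label{orbitsfinite}
Assume that $\Lambda(\alpha)\subset Z(G)$ and that almost every orbit is factorial. Then almost every orbit is finite.
\end{cor}

\begin{proof}
Let $\cO$ be factorial. The slopes of the fields in $\Gamma(\cO)$ form an ideal $\mathfrak{k}_\cO$ of $\fs_\CC$. If $z$ has slope $\xi$, then $E(z)$ has slope $\int_S\Ad_g\xi\dd g=0$, so it is a scalar. Hence for $\xi\in\mathfrak{k}_\cO$ there is a unique field $J(\xi)$ with slope $\xi$ and $E(J(\xi))=0$. By uniqueness, $J$ is linear and equivariant, so it takes values in $\Gamma(\cO)_{\leq2}$. If $\xi\in\fs$, then $-J(\xi)^*$ also has slope $\xi$, so $J(\xi)$ is skew-adjoint.

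Choose a non-zero element in each simple ideal of $\fs$. Every non-zero ideal of $\fs_\CC$ contains one of these finitely many elements. By Proposition \ref{slope}, it suffices to show for each of them, say $\xi$, that the union $X_\xi$ of the factorial orbits with $\xi\in\mathfrak{k}_\cO$ is null.

A point $x$ of a factorial orbit lies in $X_\xi$ if and only if $(a,\xi)\in L_{2,x}$ for some $a$. In this case $J(\xi)_x$ is the solution $a$ of least $L^2$-norm. So $X_\xi$ and the field $J(\xi)$ are measurable, and both are fixed by $\theta$. By Lemma \ref{global}, $X_\xi$ is null or conull. Suppose it is conull. Then the field $u_t:=\exp(tJ(\xi))$ is a unitary in $\Y$, fixed by $\theta$, and
\[
\delta_\pi(u_t)=\exp\big(t\,d\pi(\xi)\otimes1+1\otimes tJ(\xi)\big)=\pi(\exp t\xi)\otimes u_t .
\]
By Lemma \ref{eigenvectors}, $\exp t\xi\in\Lambda(\alpha)$ for every real $t$. This is impossible, since $Z(S)$ is finite.
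\end{proof}

\begin{rmk}
The normalization of $J(\xi)$ is the point where the circle behaves differently. In the example of the introduction, each orbit is a copy of the integers, and a field with non-zero slope is an affine function on it. Its additive constant cannot be chosen measurably.
\end{rmk}

\section{Finite orbits}\label{secfinite}

In this section $\cO$ is a finite factorial orbit and $\Gamma:=\Gamma(\cO)$. Constants may depend on $\cO$. We have $\dim\Gamma_{\leq n}\leq|\cO|D_n$. The Markov chain $p_{\pi_0}$ on $\cO$ is irreducible, so it has a stationary probability measure $\nu$ with full support. Then $\varphi(z):=\sum_x\nu(x)\tau_x(z_x)$ is a faithful tracial state on $\Gamma$, preserved by $\beta$ and by $\phi_{\pi_0}$. Write $\langle z,z'\rangle:=\varphi(z^*z')$ and $\|z\|_2:=\langle z,z\rangle^{1/2}$.

In the terminology of \cite{BDG23}, the first statement below says that $\varphi$ has the absorption property of a Haar element.

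\begin{lem}\label{haar}
We have $\varphi(f\cdot z)=f(e)\varphi(z)$ for $f\in\cP$, $z\in\Gamma$. There is a projection-valued measure $\Pi$ on $S$, acting on $L^2(\Gamma,\varphi)$, such that $f\cdot z=\big(\int f\dd\Pi\big)z$.
\end{lem}

\begin{proof}
By the Kadison--Schwarz inequality, $\phi_{\pi_0}$ is a contraction of the finite-dimensional Hilbert space $\Gamma_{\leq n}$. If $\phi_{\pi_0}(z)=z$, then
\[
(\tr\otimes\varphi)\big(|\delta_{\pi_0}(z)-1\otimes z|^2\big)=2\|z\|_2^2-2\,\mathrm{Re}\,\langle z,\phi_{\pi_0}(z)\rangle=0 .
\]
The coefficients of $\pi_0$ generate $\cP$, so $z$ is invariant, hence scalar. By the mean ergodic theorem, the Ces\`aro means of the powers of $\phi_{\pi_0}$ converge to $\varphi(\cdot)1$ on each $\Gamma_{\leq n}$. They commute with the action of $\cP$, which gives the first statement.

Applying $\varphi$ to \eqref{parts}, we get $\varphi(z^*(f\cdot z'))=\varphi((\check f\cdot z^*)z')$. By \eqref{product}, this means $\langle z,f\cdot z'\rangle=\langle\bar f\cdot z,z'\rangle$. The matrix entries on $S\subset\SO(s)$ thus act as commuting symmetric operators whose squares add up to $s$. So they are bounded. By Tannaka duality, their joint spectrum lies in $S$.
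\end{proof}

For $z\in\Gamma$, let $\mu_z:=\langle z,\Pi(\cdot)z\rangle$, and call $\supp z:=\supp\mu_z$ the \textbf{support} of $z$. By \eqref{product} and the trace property, $\mu_{z^*}$ is the image of $\mu_z$ under inversion, and $\mu_{\beta_g(z)}$ is its image under conjugation by $g$.

\begin{lem}\label{estimates}
There is a constant $c$ such that, for $z,z'\in\Gamma_{\leq n}$ and $f\in\cP_m$,
\begin{gather}
\|z\|\leq cD_n^{1/2}\|z\|_2,\label{sobolev}\\
\|f\cdot(zz')\|_2\leq cD_{n+2m}\Big(\iint|f(gh)|^2\dd\mu_z(g)\dd\mu_{z'}(h)\Big)^{1/2}.\label{convolution}
\end{gather}
Consequently, $\supp(zz')\subset(\supp z)(\supp z')$.
\end{lem}

\begin{proof}
Let $(b_k)$ be an orthonormal basis of $\Gamma_{\leq n}$. The element $a:=\sum_kb_k^*b_k$ does not depend on the basis, so it is fixed by $\beta$. It is thus a positive function on $\cO$ with $\nu(a)\leq|\cO|D_n$. Since $z^*z\leq\|z\|_2^2\,a$ and $\nu$ has full support, \eqref{sobolev} follows.

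Choose a basis $(f_i)$ of $\cP_m$ whose first $r$ elements are orthonormal in $L^2(\mu_z)$ and whose other elements vanish $\mu_z$-almost everywhere. Write $f(gh)=\sum_if_i(g)f_i'(h)$. The double integral in \eqref{convolution} equals $\sum_{i\leq r}\|f_i'\cdot z'\|_2^2$. Moreover $f\cdot(zz')=\sum_{i\leq r}(f_i\cdot z)(f_i'\cdot z')$, and $\|f_i\cdot z\|\leq cD_{n+2m}^{1/2}$ by \eqref{sobolev}. As $r\leq D_m$, the Cauchy--Schwarz inequality gives \eqref{convolution}.

Let $g\notin(\supp z)(\supp z')$. Choose $f\in\cP$ with $|f|\leq1$ on this compact set and $|f|\geq2$ on a neighborhood $U$ of $g$. By \eqref{convolution} applied to $f^k$, the sequence $4^k\mu_{zz'}(U)$ grows at most polynomially. Hence $\mu_{zz'}(U)=0$.
\end{proof}

The class functions in $\cP$ commute with $\beta$, so they act on $\Gamma_{\leq n}$ as commuting normal operators. They separate conjugacy classes. Therefore $\Gamma_{\leq n}$ is the orthogonal sum of the $\beta$-stable spaces
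\[
\Gamma_{\leq n}(C):=\{z\in\Gamma_{\leq n}:\supp z\subset C\},
\]
where $C$ runs over the conjugacy classes of $S$. Let $\Sigma_n$ be the finite set of classes for which this space is non-zero. It increases with $n$. By factoriality, $\Gamma_{\leq n}(\{e\})=\CC1$. Define the non-increasing function
\[
\rho(n):=\inf\{|g-e|:g\in C\in\Sigma_n,\ g\neq e\}\in(0,\infty].
\]
If $z\in\Gamma_{\leq n}$, then $z-\varphi(z)1$ is supported at distance at least $\rho(n)$ from $e$.

\begin{lem}\label{descent}
For every $0<\varepsilon<1$ there are integers $\kappa,n_0\geq1$ with the following property. If $n\geq n_0$ and $C\in\Sigma_n$ is not central, then $\rho(\kappa n)\leq\varepsilon\diam C$.
\end{lem}

\begin{proof}
Fix an integer $r\geq3/\varepsilon$, and put $\kappa:=2+4r^2$, $m:=r^2n$ and $\Delta:=\diam C>0$. Assume that $\rho(\kappa n)>\varepsilon\Delta$. We construct two approximate isometries with approximately orthogonal ranges. The errors will tend to zero as $n\to\infty$, uniformly in $C$.

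Take a unit vector $z\in\Gamma_{\leq n}(C)$. By comparing volumes in the space of real $s\times s$ matrices, $C$ is covered by at most $(3\sqrt m)^{s^2}$ balls of radius $\Delta/\sqrt m$ centered in $C$. One of them, centered at $g_1$, has $\mu_z$-measure at least $(3\sqrt m)^{-s^2}$. The function
\[
f(g):=\big(1-|g-g_1|^2/\Delta^2\big)^m
\]
belongs to $\cP_m$. It is at least $1/4$ on this ball, and $0\leq f(g)\leq\exp(-m|g-g_1|^2/\Delta^2)$ on $C$. Put $z_1:=f\cdot z/\|f\cdot z\|_2$.

The class $C$ is connected and contains a point at distance at least $\Delta/2$ from $g_1$. So there is $g_2=kg_1k^{-1}$ with $|g_1-g_2|=\Delta/r$. Put $z_2:=\beta_k(z_1)$. Then $z_1,z_2$ are unit vectors in $\Gamma_{\leq n+2m}$, and
\begin{equation}\label{gaussian}
\int\exp\big(2m|g-g_i|^2/\Delta^2\big)\dd\mu_{z_i}(g)\leq A_n:=16(3\sqrt m)^{s^2},\qquad i=1,2 .
\end{equation}
The open balls of radius $\Delta/2r$ around $g_1$ and $g_2$ are disjoint. By \eqref{gaussian}, the mass of $\mu_{z_i}$ outside the $i$-th ball is at most $A_n\exp(-n/2)$. Hence
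\begin{equation}\label{orthogonal}
|\varphi(z_1^*z_2)|\leq2A_n^{1/2}\exp(-n/4).
\end{equation}

Let $i,j\in\{1,2\}$, and put $a:=|g-g_i|/\Delta$, $b:=|h-g_j|/\Delta$. Then
\[
|g-h|\leq\frac{\Delta}{r}(1+ra+rb)\leq\frac{\Delta}{r}\exp(ra+rb),\qquad 4nr(a+b)\leq4n+2m(a^2+b^2).
\]
By \eqref{gaussian}, it follows that
\[
\iint|g-h|^{4n}\dd\mu_{z_i}(g)\dd\mu_{z_j}(h)\leq A_n^2\,(\Delta/r)^{4n}\exp(4n).
\]
The element $w_{ij}:=z_i^*z_j-\varphi(z_i^*z_j)1$ lies in $\Gamma_{\leq\kappa n}$. By assumption, $\ell\geq(\varepsilon\Delta)^2$ on its support. Since $\ell^n\cdot1=0$ and $\ell(g^{-1}h)=|g-h|^2$, inequality \eqref{convolution} gives
\[
(\varepsilon\Delta)^{2n}\|w_{ij}\|_2\leq\|\ell^n\cdot(z_i^*z_j)\|_2\leq cD_{3n+2m}A_n\,(\Delta/r)^{2n}\exp(2n).
\]
The powers of $\Delta$ cancel, and $r\varepsilon\geq3>\exp(1)$. By \eqref{sobolev}, $\|w_{ij}\|$ is bounded by a polynomial in $n$ times $(\exp(1)/3)^{2n}$.

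Together with \eqref{orthogonal}, this shows that the matrix $[z_i^*z_j]$ has norm less than $2$ once $n$ exceeds a bound independent of $C$. Its norm equals that of $z_1z_1^*+z_2z_2^*$. But $\varphi$ is a trace, so it takes the value $2$ on this element, a contradiction.
\end{proof}

\begin{prop}\label{finiteorbit}
Let $\cO$ be a finite factorial orbit. Then every $z\in\Gamma(\cO)$ is supported in $Z(S)$. In particular, $\delta_\pi(z)=1\otimes z$ whenever $\pi$ is trivial on $Z(S)$.
\end{prop}

\begin{proof}
Suppose that some $\Sigma_n$ contains a non-central class. Choose $\varepsilon\leq1/20$ such that $\varepsilon\diam S<|g-e|$ for all $g\in Z(S)\setminus\{e\}$. By Lemma \ref{descent}, there is $n_1\geq n_0$ with $\rho(n_1)\leq\varepsilon\diam S$. For $n\geq n_1$, the value $\rho(n)$ is then attained on a non-central class, whose diameter is at most $2\rho(n)$. By the same lemma,
\[
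\rho(\kappa n)\leq\rho(n)/10,\qquad n\geq n_1 .
\]
Put $n_{j+1}:=6\kappa n_j$. Let $C_j\in\Sigma_{n_j}$ be a class at distance $\rho(n_j)$ from $e$, and let $F_j:=\Gamma_{\leq3n_j}(C_j)$.

We claim that $\dim F_j>n_j$. The linear spans of $\cP_m\cdot\Gamma_{\leq n_j}(C_j)$, $0\leq m\leq n_j$, form an increasing chain of non-zero subspaces of $F_j$. If two consecutive ones were equal, they would be a finite-dimensional $\beta$-stable $\cP$-module. Its support would be a non-empty finite subset of $C_j$ invariant under conjugation. This is impossible because $C_j$ is infinite, and the claim follows.

Fix $j<k$, and let $t,t'$ belong to the linear span of $F_{j+1}\cdots F_k$. By Lemma \ref{estimates}, they are supported within distance $\sum_{i>j}\rho(n_i)\leq\rho(6n_j)/9$ of $e$. So $tt'^*$ is supported within distance $2\rho(6n_j)/9$ of $e$. If $y,y'\in F_j$, then $y^*y'-\langle y,y'\rangle1$ is supported at distance at least $\rho(6n_j)$ from $e$, so it is orthogonal to $tt'^*$. By the trace property,
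\[
\langle yt,y't'\rangle=\langle tt'^*,y^*y'\rangle=\langle y,y'\rangle\langle t,t'\rangle .
\]
By descending induction on $j$, the multiplication $F_1\otimes\dots\otimes F_k\to\Gamma$ is isometric. Its range lies in $\Gamma_{\leq4n_k}$. Therefore
\[
(6\kappa)^{k(k-1)/2}\leq n_1\cdots n_k\leq\dim\Gamma_{\leq4n_k}\leq|\cO|\big(4n_1(6\kappa)^{k-1}+1\big)^{s^2},
\]
which is false for large $k$.
\end{proof}

\section{Outerness and minimality}\label{secminimal}

We return to the setting of Section \ref{secprelim}, and begin with actions whose inner part is central.

\begin{prop}\label{central}
If $G$ is connected and $\Lambda(\alpha)\subset Z(G)$, then $\Z\subset\M\rtimes Z(G)$.
\end{prop}

\begin{proof}
If $\tilde G\to G$ is a connected finite covering, then $\M\rtimes G$ is the reduction of $\M\rtimes\tilde G$ by a central projection. The quotient map sends the relative commutant onto the relative commutant, and $Z(\tilde G)$ is the preimage of $Z(G)$. So we may assume that $G=S\times T$, with $S$ connected semisimple and $T$ a torus. We argue by induction on $\dim S$, the case $S=\{e\}$ being trivial.

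It is enough to show that $\Y\subset\M\rtimes Z(G)$. Indeed, the eigenspaces $\E$ of $\beta|_T$ span an ultraweakly dense subspace of $\Z$. They are stable under $\beta$ and $\cP(G)$ and satisfy $\E^*\E\subset\Y$, so Lemma \ref{grading} then applies to them.

Suppose that almost every orbit is factorial. By Corollary \ref{orbitsfinite}, almost every orbit is finite. By Proposition \ref{finiteorbit}, $\delta_\pi(b)=1\otimes b$ for $b\in\A^0$ and for $\pi$ trivial on $Z(S)$. We conclude by normality and \eqref{fixedpoints}.

Otherwise, Proposition \ref{dichotomy} gives a proper closed normal subgroup $H\subset S$ with $\Y\subset\M\rtimes(H\times T)$. The group $H^0$ is semisimple, of smaller dimension, and $G_1:=H^0\times T$ has center contained in $Z(G)$. By induction, $\Z\cap(\M\rtimes G_1)\subset\M\rtimes Z(G)$. Now $\Y$ is the sum of the finitely many spaces $\E=\Y\cap\lambda_h(\M\rtimes G_1)$, $h\in H$. They are stable under $\cP(G)$. They are also stable under $\beta$, because conjugation by the connected group $G$ preserves each component of $H\times T$. Since $\E^*\E\subset\Z\cap(\M\rtimes G_1)$, Lemma \ref{grading} completes the proof.
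\end{proof}

The next lemma collects standard facts about the inner part.

\begin{lem}\label{innerpart}
Let $G$ be the product of a torus and of simply connected compact simple Lie groups $G_i$. Write $G=K\times L$, where $K$ is the product of the $G_i$ contained in $\Lambda(\alpha)$ and $L$ is the product of the remaining factors. Then $\Lambda(\alpha)=K\times F$ with $F\subset Z(L)$. Moreover, $\alpha|_K=\Ad w$ for a unique continuous homomorphism $w:K\to\cU(\M)$, and $w(K)\subset\M^L$.
\end{lem}

\begin{proof}
Suppose that an element of $\Lambda(\alpha)$ has a non-central component in $G_i$. Its commutators with $G_i$ show that $\Lambda(\alpha)\cap G_i$ is not central. Every proper normal subgroup of $G_i$, closed or not, is central \cite{vdW33}. So $G_i\subset\Lambda(\alpha)$, which gives the first statement.

The Polish group $\{(k,v)\in K\times\cU(\M):\alpha_k=\Ad v\}$ is a central extension of $K$ by $\TT$, hence a compact Lie group. The extension splits because $K$ is simply connected and semisimple. The splitting is unique because $K$ has no non-trivial characters. For $l\in L$, the homomorphism $\alpha_l\circ w$ also implements $\alpha|_K$, so it equals $w$.
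\end{proof}

\begin{thm}\label{relcomm}
Let $\alpha$ be an action of a compact connected Lie group $G$ on a factor $\M$ with separable predual. Then $\M'\cap(\M\rtimes G)$ is generated by $\M'\cap(\M\rtimes Z(G))$ and by the unitaries $v^*\lambda_g$ with $g\in\Lambda(\alpha)$, $\alpha_g=\Ad v$.

If $G$ is semisimple, it is generated by these unitaries alone.
\end{thm}

\begin{proof}
Passing to a finite covering as above, we may assume that $G=K\times L$ as in Lemma \ref{innerpart}. The cocycle $(k,l)\mapsto w_k^*$ perturbs $\alpha$ to the action $(k,l)\mapsto\alpha_l$. Hence
\[
\M\rtimes G\cong\{w_k^*\lambda_k:k\in K\}''\,\bar\otimes\,(\M\rtimes L).
\]
Proposition \ref{central} applies to $L$, and the first statement follows. If $Z(G)$ is finite, apply Lemma \ref{finiteext} to $\{e\}\subset Z(G)$.
\end{proof}

We can now prove the first main result:

\begin{thm}\label{minimal}
Let $G$ be a compact Lie group and let $T:=Z(G^0)^0$.
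\begin{enumerate}
\item An outer action of $G$ on a factor with separable predual is minimal if and only if its restriction to $T$ is minimal.
\item If the Lie algebra of $G$ is semisimple, then every such action is minimal. Otherwise, $G$ has an outer action on $\R$ that is not minimal.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Minimality passes to closed subgroups. Conversely, assume that $\M'\cap(\M\rtimes T)=\CC1$. By outerness and Lemma \ref{finiteext}, $\M'\cap(\M\rtimes Z(G^0))=\CC1$. By Proposition \ref{central}, $\M'\cap(\M\rtimes G^0)=\CC1$. By Lemma \ref{finiteext} again, $\Z=\CC1$.

(2) The Lie algebra is semisimple exactly when $T=\{e\}$, in which case (1) applies. Let $T\neq\{e\}$. Take a minimal action $\gamma$ of $G$ on $\R$, for example an infinite tensor product action \cite{Wa88a}. Minimal actions contain every irreducible representation \cite[Section 3]{ILP98}. So the eigenspaces $\R_\chi$, $\chi\in\hat T$, are non-zero, and $G/T$ acts faithfully on $\R^T$.

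Let $\N:=L^\infty(\Omega)\rtimes\hat T$, with canonical unitaries $u_\chi$, where $\Omega=\{0,1\}^{\hat T}$ is the Bernoulli shift. The finite group $G/G^0$ acts on $\hat T$ by conjugation. It therefore acts on $\N$ by automorphisms $\gamma'_g$ that permute the coordinates of $\Omega$ and the unitaries $u_\chi$. Let $\M\subset\R\bar\otimes\N$ be the ultraweakly closed span of the spaces $\R_\chi\otimes L^\infty(\Omega)u_\chi$. This is a von Neumann subalgebra stable under $\alpha:=\gamma\otimes\gamma'$.

Suppose that $0\neq v\in\M$ satisfies $va=\alpha_g(a)v$ for all $a\in\M$. Then $v$ commutes with $\R^G\otimes1$, so it lies in $\M\cap(1\otimes\N)=1\otimes L^\infty(\Omega)$. Write $v=1\otimes v_0$. Taking $a\in\R^T\otimes1$ shows that $g\in T$. Taking $a\in\R_\chi\otimes u_\chi$ gives $v_0u_\chi=\chi(g)u_\chi v_0$ for all $\chi$. The shift is mixing, so $v_0$ is constant and $g=e$. Hence $\M$ is a factor and $\alpha$ is outer. An infinite-dimensional subfactor of $\R\bar\otimes\N\cong\R$ is isomorphic to $\R$ \cite{Co76}. Finally, $1\otimes L^\infty(\Omega)$ commutes with $\M^T=\R^T\bar\otimes L^\infty(\Omega)$, hence with $\M^G$. So $\alpha$ is not minimal.
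\end{proof}

For a minimal action of a compact group, $H\mapsto\M^H$ is a bijection from the closed subgroups onto the intermediate subfactors of $\M^G\subset\M$ \cite[Theorem 3.15]{ILP98}. Any two minimal actions of a compact metrizable group on $\R$ are conjugate \cite{MT07}. Hence:

\begin{cor}\label{unique}
Let $G$ be a compact Lie group with semisimple Lie algebra. The Galois correspondence holds for every outer action of $G$ on a factor with separable predual. Up to conjugacy, $G$ has exactly one outer action on $\R$.
\end{cor}

\section{Actions on the hyperfinite factor}

An action of a compact connected semisimple Lie group is also an action of its universal cover. So in this section $G$ is a compact, connected and simply connected Lie group. By the proof of Lemma \ref{innerpart}, its normal subgroups are the groups $\Lambda=K\times F$, where $G=K\times L$ is a splitting of the simple factors and $F\subset Z(L)$. The one-dimensional characters of $\Lambda$ are those of the finite group $F$. They act on $\Irr(\Lambda)$ by tensor product.

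\begin{lem}\label{center}
Let $\alpha$ be an action of $G$ on $\M$ with inner part $\Lambda=K\times F$. There is a continuous homomorphism $w:\Lambda\to\cU(\M)$ with $\alpha|_\Lambda=\Ad w$, unique up to a character of $\Lambda$. It satisfies $w(K)\subset\M^L$ and $w(F)\subset\M^G$. The isotypic projections $e_\sigma$, $\sigma\in\Irr(\Lambda)$, of $w$ generate the center of $\M^G$.
\end{lem}

\begin{proof}
On $K$ we use Lemma \ref{innerpart}. If $f\in F$ and $\alpha_f=\Ad v$, then $G$ acts on $\CC v$ by a character, which is trivial. So these unitaries $v$ lie in $\M^G$, and they commute with each other and with $w(K)$. They form an abelian extension of $F$ by $\TT$, which splits. This gives $w$, and uniqueness is clear.

The projections $e_\sigma$ are fixed by $K$ and by $L$, and they commute with $\M^G$. Let $e_G:=\int_G\lambda_g\dd g$. The map $a\mapsto ae_G$ identifies $\M^G$ with $e_G(\M\rtimes G)e_G$, whose center is $\Z^Ge_G$. By Theorem \ref{relcomm}, $\Z$ is generated by the representation $h\mapsto w_h^*\lambda_h$ of $\Lambda$. Since $\Z^G$ is central in $\Z$, it lies in the algebra generated by the isotypic projections $d_\sigma\int_\Lambda\Tr\sigma(h)\,w_h^*\lambda_h\dd h$. Multiplying such a projection on the right by $e_G$ gives $e_\sigma e_G$.
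\end{proof}

\begin{defi}
Let $\M=\R$, with tracial state $\tau$. The \textbf{inner invariant} of $\alpha$ is the probability measure $m_w(\sigma):=\tau(e_\sigma)$ on $\Irr(\Lambda(\alpha))$, considered up to the action of the one-dimensional characters. We denote its class by $m(\alpha)$.
\end{defi}

The second main result reads as follows:

\begin{thm}\label{classification}
Let $G$ be a compact, connected and simply connected Lie group. Two actions $\alpha,\alpha'$ of $G$ on $\R$ are conjugate if and only if $\Lambda(\alpha)=\Lambda(\alpha')$ and $m(\alpha)=m(\alpha')$. They are cocycle conjugate if and only if $\Lambda(\alpha)=\Lambda(\alpha')$. Every normal subgroup $\Lambda$ and every probability measure on $\Irr(\Lambda)$ occur.
\end{thm}

\begin{proof}
The conditions are clearly necessary. Fix $\Lambda=K\times F$. Let $\gamma$ be the unique outer action of $G/\Lambda$ on $\R$ given by Corollary \ref{unique}, regarded as an action of $G$.

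Let $m$ be a probability measure on $\Irr(\Lambda)$. Each $\sigma$ has a multiple that extends to an irreducible representation $\tilde\sigma$ of $G$. Choose orthogonal projections in $\R$ with traces $m(\sigma)$, and embed $\End(V_{\tilde\sigma})$ unitally in the corresponding non-zero corners. This gives a continuous homomorphism $u:G\to\cU(\R)$. The action $\Ad u\otimes\gamma$ on $\R\bar\otimes\R$ has invariants $\Lambda$ and $m$.

Now let $\alpha$ have inner part $\Lambda$, and let $w$ be any homomorphism as in Lemma \ref{center}. Let $p_\chi\neq0$ be the spectral projection of $w|_F$ for a character $\chi$. On the corner $p_\chi\R p_\chi$, the group $L$ acts through an outer action of $L/F$, because an automorphism of a factor that is inner on an invariant corner is inner. By Theorem \ref{minimal}, the fixed point algebra is an irreducible subfactor, hence of type $\mathrm{II}_1$. So it contains unital copies of all matrix algebras. Choose in it a representation of $L$ that restricts to $\bar\chi$ on $F$. Summing over $\chi$, we obtain a continuous homomorphism $u:L\to\cU(\R^L)$ with $u_f=w_f^*$ for $f\in F$.

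Then $c_{(k,l)}:=u_lw_k^*$ is an $\alpha$-cocycle with $c_h=w_h^*$ for $h\in\Lambda$. The perturbed action $\Ad c\circ\alpha$ is an outer action of $G/\Lambda$, so it is conjugate to $\gamma$. Hence, after a conjugation,
\[
\alpha_g=\Ad b_g\circ\gamma_g,\qquad\text{where $b$ is a $\gamma$-cocycle with } b|_\Lambda=w .
\]
This proves the statement on cocycle conjugacy.

Suppose that $\alpha'$ has the same invariants as $\alpha$. Choose $w'$ with $m_{w'}=m_w$, and a $\gamma$-cocycle $b'$ as above. We use Connes' $2\times2$ matrix trick. The action $\Ad(b\oplus b')\circ(\id\otimes\gamma)$ on $M_2(\CC)\otimes\R$ has inner part $\Lambda$, implemented by $w\oplus w'$. By Lemma \ref{center} and $m_w=m_{w'}$, the two diagonal matrix units have the same center-valued trace in the fixed point algebra. So they are equivalent there. This gives a unitary $v\in\R$ with $b_g'\gamma_g(v)b_g^*=v$ for all $g$, and $\Ad v$ conjugates $\alpha$ to $\alpha'$.
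\end{proof}

For example, the actions of $\SU(2)$ on $\R$ fall into three families. There is one outer action. The actions with inner part $\{\pm1\}$ are parametrized by the interval $[0,1/2]$. The inner actions are parametrized by the probability measures on the set of spins. A compact connected simple Lie group with trivial center, such as $\SO(3)$, has exactly one action on $\R$ that is not inner.

\begin{rmk}
Compactness enters through the finite multiplicities of \cite{HLS81}, and the Lie assumption through the polynomial growth of $D_n$. We do not know whether every outer action of a non-compact connected semisimple Lie group on a factor is strictly outer.
\end{rmk}

\end{document}
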